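\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amssymb,bm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem*{oldthm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\form}{\mathfrak f}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bp}{\mathbf p}
\newcommand{\bV}{\mathbf V}
\newcommand{\jb}{\langle\beta\rangle}
\numberwithin{equation}{section}

\title{The sharp $\ell^p$ range in the ergodic Waring--Goldbach problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the maximal average over the prime solutions of $x_1^k+\dots+x_n^k=\lambda$ is bounded on $\ell^p(\Z^n)$ if and only if $p>n/(n-k)$, provided that $n\ge\max\{5,2k^3/(k+2)\}$. This proves a conjecture of Anderson, Cook, Hughes and Kumchev. We also obtain the sharp range and a weak-type endpoint estimate for integer solutions, improved exponents in lower dimensions, and a pointwise ergodic theorem.
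\end{abstract}

\maketitle

\section{Introduction}

This paper concerns maximal averages over the integer points and the prime points of the surfaces
\[ \form(\bx):=x_1^k+\dots+x_n^k=\lambda, \qquad k\ge2. \]
Our aim is to find the exact range of $\ell^p$ spaces on which they are bounded.

The integral problem goes back to Magyar \cite{Magyar}. For $f:\Z^n\to\mathbb C$, put
\[ B_\lambda f(\by):=\lambda^{1-n/k}\sum_{|x_1|^k+\dots+|x_n|^k=\lambda}f(\by-\bx), \qquad B_*f:=\sup_{\lambda\in\mathbb N}|B_\lambda f|. \]
A point mass shows that $B_*$ is unbounded on $\ell^p(\Z^n)$ when $p\le n/(n-k)$. For squares, this is the only obstruction.

\begin{oldthm}[Magyar--Stein--Wainger \cite{MSW}]
If $k=2$ and $n\ge5$, then $B_*$ is bounded on $\ell^p(\Z^n)$ for all $p>n/(n-2)$.
\end{oldthm}

Ionescu \cite{Ionescu} added the restricted weak-type bound at $p=n/(n-2)$. For $k\ge3$, partial ranges were obtained by Hughes \cite{Hughes} and by Anderson, Cook, Hughes and Kumchev \cite{ACHK2}.

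The version over the primes was introduced in \cite{ACHK1}. Let $\bp$ denote a vector with prime coordinates, write $\log\bp=(\log p_1)\cdots(\log p_n)$, and set
\[ R(\lambda):=\sum_{\form(\bp)=\lambda}\log\bp, \qquad A_\lambda f(\by):=\frac1{R(\lambda)}\sum_{\form(\bp)=\lambda}(\log\bp)f(\by-\bp). \]
Define $n_*(2):=5$ and $n_*(k):=\min(2^k,k^2+k)+3$ for $k\ge3$. When $n\ge n_*(k)$, Hua's asymptotic formula \cite{Hua}, supplemented for large $k$ by \cite{BDG}, gives
\begin{equation}\label{R}
R(\lambda)\asymp\lambda^{n/k-1}
\end{equation}
for all large $\lambda$ in the arithmetic progression $\Gamma_{n,k}$ determined by the local conditions; see \cite[\S1]{ACHK1}. We delete from $\Gamma_{n,k}$ the finitely many $\lambda$ with $R(\lambda)=0$ and put
\[ A_*f:=\sup_{\lambda\in\Gamma_{n,k}}|A_\lambda f|. \]

Theorem 3 of \cite{ACHK1} bounds $A_*$ for all $p>n/(n-2)$ when $k=2$ and $n\ge7$. For $k\ge3$ it gives a range of $p$ that is not optimal, and for large $k$ it needs about $k^3$ variables. The strongest later result we know is the following, in which $1/p+1/p'=1$.

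\begin{oldthm}[Anderson--Cook--Hughes--Kumchev \cite{ACHK2}]
Let $k\ge4$ and $n\ge k^2+k+3$, or let $k=3$ and $n\ge13$. Put $\tau_k=\max\{2^{1-k},(k^2-k)^{-1}\}$. Then $A_*$ and $B_*$ are bounded on $\ell^p(\Z^n)$ when
\begin{equation}\label{old}
p'<2+\frac2k\big(1+(n-k^2-k)\tau_k\big).
\end{equation}
\end{oldthm}

It is conjectured in \cite[Remark 2]{ACHK1} that in sufficiently large dimensions the true range is $p>n/(n-k)$, that is, $p'<n/k$. Condition \eqref{old} does not reach this range in any dimension. Our main result proves the conjecture.

\begin{thm}\label{thm:sharp}
Let $k\ge2$ and $n\ge\max\{5,2k^3/(k+2)\}$. Then $A_*$ is bounded on $\ell^p(\Z^n)$ if and only if $p>n/(n-k)$. At $p=n/(n-k)$ it is not of restricted weak type.
\end{thm}

For $k=2,\dots,7$, the least admissible dimensions are $5,11,22,36,54,77$. In particular, for squares of primes we recover the whole Magyar--Stein--Wainger range, including $n=5$ and $n=6$. The positive half of Theorem \ref{thm:sharp} is a case of a more general bound. Define
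\[ \kappa:=\max\Big\{k,\ k(k+1)-\frac{(k+2)n}{2k}\Big\}. \]
Then $\kappa=k$ exactly when $n\ge2k^3/(k+2)$, and $\kappa<n/2$ when $n>k^2$.

\begin{thm}\label{thm:primes}
If $k\ge2$ and $n\ge n_*(k)$, then $A_*$ is bounded on $\ell^p(\Z^n)$ for all $p>n/(n-\kappa)$.
\end{thm}

We deduce this from the corresponding statement over the integers, where the endpoint is also accessible.

\begin{thm}\label{thm:integers}
Let $k\ge3$ and $n>k^2$. Then $B_*$ is bounded on $\ell^p(\Z^n)$ for all $p>n/(n-\kappa)$. If $n>2k^3/(k+2)$, then $B_*$ is of weak type $(p,p)$ at $p=n/(n-k)$.
\end{thm}

\begin{remark}
Theorem \ref{thm:primes} strictly improves \eqref{old} for every pair $(n,k)$ to which the latter applies. This follows from $\kappa\le\max\{k,k^2-n/2\}$ and $\tau_k\le\min\{1/4,2/k\}$. For thirteen cubes, the range $p>17/11$ becomes the optimal range $p>13/10$.
\end{remark}

\begin{remark}
We do not obtain the optimal range when $n<2k^3/(k+2)$, and we do not expect this threshold to be the true one. Boundedness of $B_*$ on any $\ell^p$ implies the expected upper bound for the number of representations in Waring's problem. As far as we know, that bound is available only for $n\ge k^2-O(k)$. Our threshold is thus asymptotically twice the present limit of the circle method. The factor $2$ comes from the $TT^*$ argument described below.
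\end{remark}

Now let $T=(T_1,\dots,T_n)$ be commuting invertible measure preserving transformations of a measure space $(X,\mu)$. Write $T^{\mathbf m}=T_1^{m_1}\cdots T_n^{m_n}$ and
\[ \mathcal A_\lambda f:=\frac1{R(\lambda)}\sum_{\form(\bp)=\lambda}(\log\bp)\,f\circ T^{\bp}. \]
The family is \emph{fully ergodic} if, for every $s\ge1$, the only functions in $L^2(X)$ invariant under all of $T_1^s,\dots,T_n^s$ are the constants. The next result extends Theorem 4 of \cite{ACHK1} in both $n$ and $p$.

\begin{thm}\label{thm:ergodic}
Let $k\ge2$, $n\ge n_*(k)$ and $p>n/(n-\kappa)$. If $T$ is fully ergodic on a probability space $(X,\mu)$ and $f\in L^p(X)$, then $\mathcal A_\lambda f\to\int f\,d\mu$ almost everywhere as $\lambda\to\infty$ in $\Gamma_{n,k}$.
\end{thm}

Let us describe the method. The circle method writes an average of radius about $N$ as an integral over $\theta\in\T$ of the $n$th tensor power of a one-dimensional operator, namely convolution with $N^{-1}e(\theta x^k)$ on an interval of length about $N$. In \cite{MSW,Hughes,ACHK1,ACHK2} the minor arcs are estimated on $\ell^2$ and then interpolated with a trivial bound on $\ell^1$. To reach $p=n/(n-k)$ in this way, one would need essentially square-root cancellation in Weyl sums.

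We instead estimate the one-dimensional operator directly on $\ell^r$, with $r=p'$. What is needed is a bound of $N^{-1/r}$ on average over $\theta$, which is a much weaker demand when $r$ is large. We apply $TT^*$, in the manner of the Hal\'asz--Montgomery large values method \cite{Montgomery}. The diagonal gives exactly $N^{-1/r}$. The other entries are Weyl sums of degree $k-1$, which we control by Vinogradov's mean value theorem and a shifting argument of Wooley \cite{Wooley12}; that argument was applied in degree $k$ in \cite{ACHK2}.

The passage from integers to primes follows the comparison argument of \cite[\S5]{ACHK1}. For five and six squares it needs a new $\ell^2$ estimate, which we obtain from a lattice version of C\'ordoba's argument \cite{Cordoba}. On the major arcs we use Bourgain's multi-frequency method \cite{Bourgain}.

Section \ref{sec:sums} collects estimates for exponential sums. Section \ref{sec:weyl} contains the $\ell^r$ bounds, and Section \ref{sec:int} proves Theorem \ref{thm:integers}. Section \ref{sec:primes} decomposes the averages over the primes. Theorems \ref{thm:sharp} and \ref{thm:primes} are proved in Section \ref{sec:comparison}, and Theorem \ref{thm:ergodic} in Section \ref{sec:app}. A maximal estimate used twice is proved in the appendix.

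\subsection*{Notation}
We write $e(t)=e^{2\pi it}$, $L=\log N$ and $\jb=1+|\beta|$. The distance from a real number $t$ to $\Z$ is $\|t\|$, and $|\cdot|$ is the maximum norm on vectors. Fractions $a/q$ and $b/r$ are reduced and taken modulo $1$. For an operator, $\|\cdot\|_r$ is the norm on $\ell^r$. Sums and suprema over $N$ run over powers of $2$. Implied constants may depend on $n$, $k$, the Lebesgue exponents, an arbitrary $\eps>0$, and the parameters $B$ and $C$ below.

\section{Bounds for exponential sums and integrals}\label{sec:sums}

\begin{lemma}\label{lem:osc}
Let $2\le d\le k$, $Y\ge1$ and $\eta\in\R$. Let $P(t)=\alpha t^d+\cdots$ be a real polynomial of degree at most $d$ whose coefficients are $O(Y)$. If $\chi$ is supported in $[-1,2]$ and $\|\chi\|_{C^2}\lesssim1$, then
\[ \sum_{l\in\Z}\Big|\int\chi(t)e\big(P(t)+Y(l+\eta)t\big)\,dt\Big|\lesssim(1+|\alpha|)^{-1/d}. \]
\end{lemma}

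\begin{proof}
Van der Corput's $d$th derivative estimate gives this bound for each term. Apart from $O(1)$ values of $l$, we have $|l+\eta|\ge1$ and the phase has derivative of size $\gtrsim Y|l+\eta|$. Its higher derivatives are $O(Y)$, so two integrations by parts bound such a term by $(Y|l+\eta|)^{-2}$. These terms sum to $O(Y^{-2})$, and $1+|\alpha|\lesssim Y$.
\end{proof}

For $d\ge2$ and a positive integer $N$, define
\[ W_d(\alpha):=\sup_{P,I}\frac1N\Big|\sum_{x\in I}e(P(x))\Big|, \qquad w_d(\alpha):=\#\{y\in\Z:|y|<N,\ \|d\alpha y\|\le N^{1-d}\}. \]
Here $P$ runs over all real polynomials of the form $\alpha x^d+(\text{lower order terms})$, and $I$ over all sets of at most $3N$ consecutive integers. Note that $w_d\ge1$. The next lemma is a weighted form of the argument of \cite[Theorem 2.1]{Wooley12}.

\begin{lemma}\label{lem:shift}
For $d\ge2$, one has
\[ \int_\T\frac{W_d(\alpha)^{d(d+1)}}{w_d(\alpha)}\,d\alpha\lesssim N^{-d-1+\eps}. \]
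\end{lemma}

\begin{proof}
Put $s=d(d+1)/2$. Vinogradov's mean value theorem \cite{BDG,Wooley16} states that
\[ \int_{\T^d}\Big|\sum_{1\le x\le M}e(\gamma_dx^d+\dots+\gamma_1x)\Big|^{2s}d\bm\gamma\lesssim M^{s+\eps}. \]
Let $F(\bm\gamma)$ be the maximum of $N^{-1}|\sum_{x\in I}e(\gamma_dx^d+\dots+\gamma_1x)|$ over intervals $I\subset[1,4N]$. We may detect the condition $x\in I$ by a Fourier integral, which alters only $\gamma_1$ and costs a factor $O(\log 2N)$. Hence $\int F^{2s}\lesssim N^{-s+\eps}$.

Fix $\alpha$, and choose $P$ and $I$ for which the normalized sum is at least $W_d(\alpha)/2$. After a translation, $I\subset[1,3N]$. For $1\le y\le N$, let $\gamma_j(y)$ be the coefficient of $x^j$ in $P(x-y)$, so that
\[ \gamma_d(y)=\alpha, \qquad \gamma_{d-1}(y)=\gamma_{d-1}(0)-d\alpha y. \]
Let $\mathcal B_y\subset\T^d$ be the box given by $\|\gamma_j-\gamma_j(y)\|\le\frac12N^{-j}$ for $1\le j\le d$. It has measure $N^{-s}$. Partial summation over $I+y$ shows that $W_d(\alpha)\lesssim F(\bm\gamma)$ on $\mathcal B_y$. By the formula for $\gamma_{d-1}(y)$, no point lies in more than $w_d(\alpha)$ of these boxes. Summing over $y$, we get
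\[ N^{1-s}W_d(\alpha)^{2s}\lesssim w_d(\alpha)\int_{\|\gamma_d-\alpha\|\le\frac12N^{-d}}F(\bm\gamma)^{2s}\,d\bm\gamma. \]
Now divide by $w_d(\alpha)$ and integrate over $\alpha$.
\end{proof}

If $|\theta-a/q|\le q^{-2}$, then the points $m\theta$, with $m$ in an interval of length $q/2$, are $1/(2q)$-separated modulo $1$. Therefore
\begin{equation}\label{count}
\#\{1\le m\le M:\|m\theta\|\le\delta\}\lesssim(1+M/q)(1+q\delta).
\end{equation}

We turn to sums over primes. Write
\begin{gather*}
s_N(\theta,\xi):=\frac1N\sum_{\substack{x\le N\\x\text{ prime}}}(\log x)e(\theta x^k+\xi x), \qquad I(\beta,u):=\int_0^1e(\beta t^k+ut)\,dt,\\
g(a/q,b/r):=\frac1{\varphi([q,r])}\sum_{x\in(\Z/[q,r]\Z)^*}e\Big(\frac{ax^k}q+\frac{bx}r\Big).
\end{gather*}
Chebyshev's bound gives $s_N\lesssim1$. By \cite{Shparlinski} (see \cite[(2.4)]{ACHK1} and Lemma 1 there) and \cite[Theorem 7.3]{Vaughan},
\begin{equation}\label{gI}
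g(a/q,b/r)\lesssim[q,r]^{-1/2+\eps}, \qquad I(\beta,u)\lesssim(1+|\beta|+|u|)^{-1/k}.
\end{equation}
For $C>0$, let
\[ \mathfrak N:=\{a/q+\beta N^{-k}:q\le L^C,\ |\beta|\le L^C\}, \qquad \mathfrak n:=\T\setminus\mathfrak N. \]
We quote two known estimates.

\begin{lemma}\label{lem:quoted}
\emph{(i)} For every $B>0$ there is a $C>0$ such that $s_N(\theta,\xi)\lesssim L^{-B}$ uniformly for $\theta\in\mathfrak n$ and $\xi\in\T$.

\emph{(ii)} If $k\ge3$, then $\int_\T\sup_\xi|s_N(\theta,\xi)|^{n_*(k)-1}\,d\theta\lesssim N^{-k}L^{n_*(k)-1}$.
\end{lemma}

Part (i) is \cite[Lemma 2]{ACHK1} combined with Dirichlet's approximation theorem; estimates of this kind go back to Vinogradov and Hua \cite{Hua}. Part (ii) is \cite[Lemma 5]{ACHK1}, which rests on \cite{BR} and \cite{BDG}.

\begin{lemma}\label{lem:approx}
Let $B,C>0$, and let $Q=Q_N$ be the least power of $2$ exceeding $L^{2B+5C+8}$. For large $N$, and uniformly for $q,|\beta|\le L^C$ and $\xi\in\T$,
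\[ s_N(a/q+\beta N^{-k},\xi)=\sum_{\substack{b/r:\ r\le Q\\|\xi-b/r|\le Q/N}}g(a/q,b/r)I\big(\beta,N(\xi-b/r)\big)+O(L^{-B}). \]
The sum has at most one term.
\end{lemma}

\begin{proof}
If the sum has a term, split the primes into classes modulo $[q,r]$, and apply the Siegel--Walfisz theorem and partial summation.

Suppose that the sum is empty, and let $c\in\Z$. By Dirichlet's theorem, there is a fraction $b/r$ with $r\le Nq/Q$ and $|\xi+c/q-b/r|\le Q/(qrN)$. We must have $r>Q/q$, since otherwise $b/r-c/q$ would supply a term. Vinogradov's estimate \cite[Theorem 3.1]{Vaughan} then gives, for all $M\le N$,
\[ \sum_{\substack{x\le M\\x\text{ prime}}}(\log x)e\big((\xi+c/q)x\big)\lesssim NL^4(q/Q)^{1/2}. \]
Expand $e(ax^k/q)$ in the characters $e(cx/q)$, and remove $e(\beta(x/N)^k)$ by partial summation. This yields $s_N\lesssim q\jb L^4(q/Q)^{1/2}\lesssim L^{-B}$.
\end{proof}

\section{Bounds for Weyl operators}\label{sec:weyl}

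In this section and the next, $k\ge3$ and $n>k^2$. Let $\phi$ be the convolution of $\mathbf 1_{[-1/2,3/2]}$ with a smooth probability density supported in $(-1/2,1/2)$. Then $0\le\phi\le1$, $\phi=1$ on $[0,1]$, $\phi$ is supported in $(-1,2)$, and
\begin{equation}\label{partition}
\sum_{m\in\Z}\phi(t+m)=2 \qquad (t\in\R).
\end{equation}
For any positive integer $N$, define an operator on functions on $\Z$ by
\[ Vf(y)=V_{N,\theta}f(y):=\frac1N\sum_{x\in\Z}\phi(x/N)e(\theta x^k)f(y-x). \]
Let $\bV_{N,\theta}$ be the operator on $\Z^n$ that applies $V_{N,\theta}$ in each variable. Since $V$ is a convolution, duality and Fubini's theorem give
\begin{equation}\label{tensor}
\|\bV_{N,\theta}\|_p\le\|V_{N,\theta}\|_p^n=\|V_{N,\theta}\|_{p'}^n.
\end{equation}
The operator $VV^*$ is convolution with $h\mapsto S_h/N$, where
\[ S_h=S_h(\theta):=\frac1N\sum_x\phi\Big(\frac{x+h}N\Big)\phi\Big(\frac xN\Big)e\big(\theta((x+h)^k-x^k)\big). \]
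We have $S_h\lesssim1$, and $S_h=0$ for $|h|\ge3N$. Put $r_1=k(k-1)$ and
\[ \Sigma(\theta):=\frac1N\sum_{h\ne0}|S_h(\theta)|^{r_1/2}, \qquad H(\theta):=\|V_{N,\theta}\|_2^{k^2}+\Sigma(\theta)^2. \]
Finally, define the increasing function
\[ \omega(\nu):=\min\Big\{\frac\nu2,\ \frac{2k\nu+(k+2)n}{2k^2(k+1)}\Big\}. \]
We have $\omega(\nu)>1$ for $\nu>\kappa$, and $\omega(k)>1$ if $n>2k^3/(k+2)$.

\begin{lemma}\label{lem:TT}
Let $2\le r<\infty$ and $\nu=n/r$. For every $\theta$,
\begin{align}
\|V\|_r^r&\lesssim\frac1N\sum_h|S_h|^{r/2},\label{TT1}\\
\|V\|_r^n&\lesssim N^{-\nu}+H(\theta)^{\omega(\nu)}.\label{TT2}
\end{align}
\end{lemma}

\begin{proof}
Split $f$ into pieces supported on intervals of length $N$. The images of the pieces under $V$ have boundedly overlapping supports. H\"older's inequality on each piece therefore gives
\begin{equation}\label{local}
\|V\|_r^2\lesssim N^{1-2/r}\|V\|_{\ell^2\to\ell^r}^2=N^{1-2/r}\|VV^*\|_{\ell^{r'}\to\ell^r}.
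\end{equation}
By Young's inequality, the last norm is at most $N^{-1}\|(S_h)_h\|_{\ell^{r/2}}$. This proves \eqref{TT1}.

If $r\ge r_1$, then \eqref{TT1} gives $\|V\|_r^r\lesssim N^{-1}+\Sigma$. In this range $\omega(\nu)=\nu/2$, so \eqref{TT2} follows.

Now let $r\le r_1$, and write $VV^*=(S_0/N)\,\mathrm{Id}+D$. The multiplier of $VV^*$ takes values in $[0,\|V\|_2^2]$ and has mean $S_0/N$. Together with Young's inequality, this shows that
\[ \|D\|_2\le\|V\|_2^2, \qquad \|D\|_{\ell^{r_1'}\to\ell^{r_1}}\le N^{2/r_1-1}\Sigma^{2/r_1}. \]
Define $t\in[0,1]$ by $1/r=(1-t)/2+t/r_1$. By \eqref{local} and the Riesz--Thorin theorem,
\[ \|V\|_r^2\lesssim N^{-2/r}+\|V\|_2^{2(1-t)}\Sigma^{2t/r_1}. \]
Hence $\|V\|_r^n\lesssim N^{-\nu}+\|V\|_2^u\Sigma^v$, where $u=n(1-t)$ and $v=nt/r_1$. From $u+r_1v=n$ and $u/2+v=\nu$ we find $v=(n-2\nu)/((k-2)(k+1))$, and then
\[ \frac u{k^2}+\frac v2=\frac{2\nu}{k^2}+\frac{k^2-4}{2k^2}\,v=\frac{2k\nu+(k+2)n}{2k^2(k+1)}=\omega(\nu). \]
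Since $\|V\|_2^u\Sigma^v\le H^{u/k^2+v/2}$, the lemma follows.
\end{proof}

\subsection{The minor arcs}
Let
\[ \mathfrak M:=\{a/q+\beta N^{-k}:q\le N,\ |\beta|\le N/q\}, \qquad \mathfrak m:=\T\setminus\mathfrak M. \]
By Dirichlet's theorem, each $\theta\in\mathfrak m$ has an approximation
\begin{equation}\label{minor}
|\theta-a/q|\le q^{-2}, \qquad N<q\le N^{k-1}.
\end{equation}

\begin{lemma}\label{lem:minor}
There is a $\delta_0=\delta_0(k)>0$ such that
\[ \sup_{\mathfrak m}H\lesssim N^{-\delta_0}, \qquad \int_{\mathfrak m}H(\theta)\,d\theta\lesssim N^{-k+\eps}. \]
\end{lemma}

\begin{proof}
Partial summation gives $\|V\|_2\lesssim W_k(\theta)$, and $|S_h|\lesssim W_{k-1}(kh\theta)$ for $h\ne0$. By \eqref{minor} and Weyl's inequality \cite[Lemma 2.4]{Vaughan}, we have $\|V\|_2\lesssim N^{-2^{1-k}+\eps}$ on $\mathfrak m$. If $m$ is the multiplier of $V$, then Parseval's identity and $r_1\ge4$ give
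\[ \Sigma\lesssim\frac1N\sum_h|S_h|^2=N\int_\T|m|^4\le S_0\|V\|_2^2. \]
This proves the pointwise bound.

By \eqref{count} and \eqref{minor}, $w_k(\theta)\lesssim1$ on $\mathfrak m$. H\"older's inequality and Lemma \ref{lem:shift} with $d=k$ now yield
\[ \int_{\mathfrak m}\|V\|_2^{k^2}\,d\theta\le\Big(\int_{\mathfrak m}\|V\|_2^{k(k+1)}\,d\theta\Big)^{k/(k+1)}\lesssim N^{-k+\eps}. \]

It remains to treat $\Sigma^2$. With $h$ running over $0<|h|<3N$, Cauchy's inequality gives
\begin{equation}\label{CS}
\Sigma(\theta)^2\lesssim\frac1{N^2}\Big(\sum_hw_{k-1}(kh\theta)\Big)\Big(\sum_h\frac{W_{k-1}(kh\theta)^{k(k-1)}}{w_{k-1}(kh\theta)}\Big).
\end{equation}
The first sum counts the pairs $(h,y)$ with $|y|<N$ and $\|k(k-1)hy\theta\|\le N^{2-k}$. There are $O(N)$ pairs with $y=0$. For $\theta\in\mathfrak m$, the divisor bound, \eqref{count} and \eqref{minor} show that the number of other pairs is
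\[ \lesssim N^\eps(1+N^2/q)(1+qN^{2-k})=N^\eps(1+N^2/q+qN^{2-k}+N^{4-k})\lesssim N^{1+\eps}. \]
The map $\theta\mapsto kh\theta$ preserves measure on $\T$. By Lemma \ref{lem:shift} with $d=k-1$, the second sum in \eqref{CS} therefore has integral $O(N^{1-k+\eps})$ over $\T$. Hence $\int_{\mathfrak m}\Sigma^2\lesssim N^{-k+2\eps}$.
\end{proof}

Lemmas \ref{lem:TT} and \ref{lem:minor} give our main estimate. If $2\le r<\infty$, $\nu=n/r$ and $\omega(\nu)\ge1$, then
\begin{equation}\label{key}
N^k\int_{\mathfrak m}\|V_{N,\theta}\|_r^n\,d\theta\lesssim N^{k-\nu}+N^{-\delta_0(\omega(\nu)-1)+\eps}.
\end{equation}

\subsection{The major arcs}

\begin{lemma}\label{lem:major}
Let $2\le r\le n/k$, and let $\theta=a/q+\beta N^{-k}$ with $q\le N$ and $|\beta|\le N/q$. Then $\|V_{N,\theta}\|_r^n\lesssim(q\jb)^{-9/4}$.
\end{lemma}

\begin{proof}
Let $0<|h|<3N$ and $q_h=q/(q,h)$. The function $x\mapsto e(a((x+h)^k-x^k)/q)$ has period $q_h$. Its Fourier coefficients $c_l$ are normalized complete sums modulo $q_h$ of polynomials of degree $k-1\ge2$ with leading coefficient $kah/(q,h)$. The greatest common divisor of this coefficient and $q_h$ is at most $k$. So Hua's bound \cite[Theorem 7.1]{Vaughan} gives $c_l\lesssim q_h^{-1/(k-1)+\eps}$. By Poisson summation,
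\[ S_h=\sum_{l\in\Z}c_l\int\phi(t)\phi(t+h/N)\,e\big(\beta((t+h/N)^k-t^k)+Nlt/q_h\big)\,dt. \]
Lemma \ref{lem:osc}, with $d=k-1$ and $Y=N/q_h\ge\max(1,|\beta|)$, gives
\[ |S_h|^{k-1}\lesssim q^{\eps-1}(q,h)(1+|\beta h|/N)^{-1}. \]
We sum over $h$, grouping the terms according to the divisor $(q,h)$ of $q$. Since also $S_0\lesssim1\lesssim N/(q\jb)$, we obtain
\[ \frac1N\sum_h|S_h|^{k-1}\lesssim\frac1{q\jb}+q^{\eps-1}\sum_{d\mid q}\int_0^3\frac{dt}{1+|\beta|t}\lesssim(q\jb)^{-1+2\eps}. \]
By \eqref{TT1}, $\|V\|_r^r\lesssim(q\jb)^{-1+2\eps}$ for $r\ge2k-2$. For $2\le r\le2k-2$, duality and interpolation give $\|V\|_r\le\|V\|_{2k-2}$. The lemma follows, because $n/r\ge3$ and $n/(2k-2)>k^2/(2k-2)\ge9/4$.
\end{proof}

\section{The integral maximal function}\label{sec:int}

To prove Theorem \ref{thm:integers}, we may assume that $f\ge0$. By reflecting coordinates, it suffices to treat the part of $B_\lambda$ in which all $x_i\ge0$. If $(N/2)^k<\lambda\le N^k$, positivity and orthogonality bound this part by a constant times
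\[ N^k\int_\T e(-\lambda\theta)\bV_{N,\theta}f\,d\theta. \]
Its supremum over $\lambda$ is therefore at most a constant times
\begin{equation}\label{split}
\sum_{a/q}\int_\R\bV^*_{a/q,\beta}f\,d\beta+\sup_N\mathcal M_Nf,
\end{equation}
where
\[ \bV^*_{a/q,\beta}f:=\sup_{N\ge q\max(1,|\beta|)}|\bV_{N,a/q+\beta N^{-k}}f|, \qquad \mathcal M_Nf:=N^k\int_{\mathfrak m}|\bV_{N,\theta}f|\,d\theta. \]

\begin{lemma}\label{lem:Vstar}
If $n/(n-k)\le p\le2$, then $\|\bV^*_{a/q,\beta}\|_p\lesssim q^{-11/5}\jb^{-3/2}$.
\end{lemma}

\begin{proof}
There are $O(\log(2q\jb))$ scales $N\le(2q\jb)^5$. By \eqref{tensor} and Lemma \ref{lem:major}, each contributes $O((q\jb)^{-9/4})$, which is acceptable.

For larger $N$ we factor the operator, in the spirit of \cite{MSW}. Put $M=N/q$ and $\psi(\mathbf t)=\prod_i\phi(t_i)e(\beta t_i^k)$. Let $P_N$ be convolution with $(2M)^{-n}\psi(\bx/N)\mathbf 1_{q\Z^n}(\bx)$. The kernel of $P_N\bV_{q,a/q}$ at $\bx$ is
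\[ \frac{e(a\form(\bx)/q)}{(2N)^n}\sum_{\bz\equiv\bx\ (\mathrm{mod}\ q)}\psi\Big(\frac{\bx-\bz}N\Big)\prod_i\phi\Big(\frac{z_i}q\Big). \]
By \eqref{partition}, this equals $N^{-n}e(a\form(\bx)/q)\big(\psi(\bx/N)+O(q\jb/N)\big)$, and it vanishes unless $|\bx|\lesssim N$. Hence
\[ \|\bV_{N,a/q+\beta N^{-k}}-P_N\bV_{q,a/q}\|_p\lesssim q\jb/N. \]
These errors sum to $O((q\jb)^{-4})$. Lemma \ref{lem:major} with $N=q$ and $\beta=0$ gives $\|\bV_{q,a/q}\|_p\lesssim q^{-9/4}$. It thus suffices to show that $P_*f:=\sup_{N>(2q\jb)^5}|P_Nf|$ satisfies $\|P_*\|_p\lesssim\jb^{-3/2}$.

Identify each coset of $q\Z^n$ with $\Z^n$. There $P_*$ is dominated by the Hardy--Littlewood maximal function, so $\|P_*\|_{p_1}\lesssim1$ for all $p_1>1$. The multiplier of $P_N$ on a coset is
\[ J(\bm\eta)=\prod_{i=1}^n\frac1{2M}\sum_x\phi(x/M)e\big(\beta(x/M)^k+\eta_ix\big), \qquad \bm\eta\in[-\tfrac12,\tfrac12)^n. \]
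Poisson summation and Lemma \ref{lem:osc}, with $d=k$ and $Y=M$, give $J\lesssim\jb^{-n/k}$. Partial summation gives $J(\bm\eta)\lesssim\jb/(M|\bm\eta|)$, and plainly $J(\bm\eta)-J(\mathbf 0)\lesssim M|\bm\eta|$. Apply Lemma \ref{lem:multi} of the appendix with $s=0$ and $\gamma=\jb^{-n/k}$, indexing $J$ by the power of $2$ in $(M/2,M]$. We get $\|P_*\|_2\lesssim\jb^{-n/k+\eps}$. Interpolation, with $p_1$ close to $1$, yields $\|P_*\|_p\lesssim\jb^{-2n/(kp')+\eps}$. This suffices because $p'\le n/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integers}]
By Lemma \ref{lem:Vstar}, the first term of \eqref{split} is bounded on $\ell^p$ for $n/(n-k)\le p\le2$. Let $n/(n-\kappa)<p\le2$, so that $\nu=n/p'>\kappa$. By Minkowski's inequality, \eqref{tensor} and \eqref{key}, $\|\mathcal M_N\|_p$ is bounded by a negative power of $N$. Summing over $N$ proves the strong bound for $p\le2$. The argument also covers $p>2$: applying the $\ell^2$ bound to the indicator function of a large cube shows that the kernels of the positive operators $B_\lambda$ have bounded mass, so we may interpolate with $\ell^\infty$.

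Now let $n>2k^3/(k+2)$ and $p=n/(n-k)$. Since $\omega(k)>1$, we can fix $p_1\in(p,2)$ so close to $p$ that the first term dominates in \eqref{key} with $r=p_1'$. Then
\begin{equation}\label{p1}
\|\mathcal M_N\|_{p_1}^{p_1}\lesssim N^{p_1(k-n/p_1')}=N^{-(n-k)(p_1-p)}.
\end{equation}
By homogeneity, it is enough to show that $\#\{\sup_N\mathcal M_Nf>1\}\lesssim\|f\|_p^p$. Put $f_N=f\mathbf 1_{\{f\le N^{n-k}\}}$, and let $\Omega$ be the union over $\bz\in\Z^n$ of the cubes
\[ \{\by:|\by-\bz|<2f(\bz)^{1/(n-k)}\} \qquad\text{with } f(\bz)>1. \]
Then $\#\Omega\lesssim\|f\|_p^p$. The kernel of $\bV_{N,\theta}$ is supported in $|\bx|<2N$, so $\mathcal M_Nf=\mathcal M_Nf_N$ outside $\Omega$ for every $N$. By Chebyshev's inequality and \eqref{p1},
\[ \sum_N\#\{\mathcal M_Nf_N>1\}\lesssim\sum_{\bz}f(\bz)^{p_1}\sum_{N:\,N^{n-k}\ge f(\bz)}N^{-(n-k)(p_1-p)}\lesssim\sum_{\bz}f(\bz)^p. \qedhere \]
\end{proof}

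\section{Decomposition of the averages over the primes}\label{sec:primes}

From now on, $k\ge2$ and $n\ge n_*(k)$. We work on a $\sigma$-finite system $(X,\mu,T)$. The case $X=\Z^n$, $T^{\mathbf m}\by=\by-\mathbf m$ gives $\mathcal A_\lambda=A_\lambda$. For a bounded Borel function $m$ on $\T^n$, the spectral theorem defines an operator $m(T)$ on $L^2(X)$, with $e(\mathbf m\cdot\bm\xi)$ corresponding to $f\mapsto f\circ T^{\mathbf m}$. Put
\[ U_{N,\theta}f:=N^{-n}\sum_{|\bp|\le N}(\log\bp)e(\theta\form(\bp))\,f\circ T^{\bp}. \]
This operator has multiplier $\prod_is_N(\theta,\xi_i)$.

Fix $C>0$, and consider only $N\ge N_0$, where $N_0$ is sufficiently large in terms of $C$. Let $\Gamma(N)=\Gamma_{n,k}\cap((N/2)^k,N^k]$. For $\lambda\in\Gamma(N)$, orthogonality gives $\mathcal A_\lambda=M_\lambda+E_\lambda$, where
\[ M_\lambda:=\frac{N^n}{R(\lambda)}\int_{\mathfrak N}e(-\lambda\theta)U_{N,\theta}\,d\theta, \qquad E_\lambda:=\frac{N^n}{R(\lambda)}\int_{\mathfrak n}e(-\lambda\theta)U_{N,\theta}\,d\theta. \]
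By \eqref{R}, $N^n/R(\lambda)\lesssim N^k$.

\subsection{The major arc contribution}
Call $N\ge N_0$ \emph{admissible} for $(q,\beta)$ if $q,|\beta|\le L^C$. Let $U^*_{a/q,\beta}f$ be the supremum of $|U_{N,a/q+\beta N^{-k}}f|$ over admissible $N$. For $\lambda\in\Gamma(N)$,
\begin{equation}\label{Mdom}
|M_\lambda f|\lesssim\sum_{a/q:\ q\le L^C}\int_{|\beta|\le L^C}|U_{N,a/q+\beta N^{-k}}f|\,d\beta\le\sum_{a/q}\int_\R U^*_{a/q,\beta}f\,d\beta.
\end{equation}

\begin{prop}\label{prop:major}
For $f\in L^2(X)$, one has
\[ \|U^*_{a/q,\beta}f\|_2\lesssim q^{-n/2+\eps}\jb^{-n/k+\eps}\|f\|_2. \]
If the spectral measure of $f$ has no atom at a rational point, then $U_{N,a/q+\beta N^{-k}}f\to0$ almost everywhere as $N\to\infty$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:approx} with $B=2Cn+2$ in each coordinate. Let $\mathcal R_s$, $s\ge0$, be the set of rational points $\bm\rho\in\T^n$ whose largest coordinate denominator lies in $(2^{s-1},2^s]$. For admissible $N$, the multiplier of $U_{N,a/q+\beta N^{-k}}$ equals
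\[ \sum_{2^s\le Q_N}m_{N,s}(\bm\xi)+O(L^{-B}), \qquad m_{N,s}(\bm\xi):=\sum_{\bm\rho\in\mathcal R_s}G(\bm\rho)J_N(\bm\xi-\bm\rho), \]
where
\[ G(\bm\rho)=\prod_ig(a/q,\rho_i), \qquad J_N(\bm\eta)=\mathbf 1_{\{|\bm\eta|\le Q_N/N\}}\prod_iI(\beta,N\eta_i). \]
Admissible $N$ satisfy $q\jb\le2L^{2C}$, so the errors $L^{-B}$ sum to $O((q\jb)^{-n})$.

By \eqref{gI}, the maximum $G_s$ of $|G|$ on $\mathcal R_s$ satisfies
\[ G_s\lesssim q^{-(n-1)/2+\eps}\max(q,2^s)^{-1/2+\eps}. \]
Also $J_N(\bm\eta)\lesssim\min\{\jb^{-n/k},(N|\bm\eta|)^{-1/k}\}$ and $J_N(\bm\eta)-J_N(\mathbf 0)\lesssim N|\bm\eta|$. If $2^s\le Q_N$ and $N_0$ is large, then $Q_N/N\le4^{-s-1}$. Lemma \ref{lem:multi} with $\gamma=\jb^{-n/k}$ therefore gives
\begin{equation}\label{each-s}
\Big\|\sup_N|m_{N,s}(T)f|\Big\|_2\lesssim(s+1)G_s\jb^{-n/k+\eps}\|f\|_2,
\end{equation}
the supremum being over admissible $N$ with $Q_N\ge2^s$. Summing over $s$ proves the first assertion.

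For the second, restrict the suprema to $N\ge N_1$. In \eqref{each-s} we may then replace $f$ by its spectral projection onto the set of points within $\sup_{N\ge N_1}Q_N/N$ of $\mathcal R_s$. For each $s$, the norm of this projection tends to $0$ as $N_1\to\infty$. By dominated convergence in $s$, and the summability of $L^{-B}$, we get $\|\sup_{N\ge N_1}|U_{N,a/q+\beta N^{-k}}f|\|_2\to0$.
\end{proof}

Now take $X=\Z^n$. The Bourgain--Wierdl theorem \cite{Wierdl,MT} states that the maximal operator
\[ f\mapsto\sup_N\frac1N\sum_{x\le N,\ x\text{ prime}}(\log x)|f(\cdot-x)| \]
is bounded on $\ell^{p_1}(\Z)$ for every $p_1>1$. Applying it in each variable gives $\|U^*_{a/q,\beta}\|_{p_1}\lesssim1$. Interpolating with Proposition \ref{prop:major}, with $p_1$ close to $1$, we find that for $1<p\le2$,
\[ \|U^*_{a/q,\beta}\|_p\lesssim q^{-n/p'+\eps}\jb^{-2n/(kp')+\eps}. \]
If $n/p'>k$, this is summable over $a/q$ and integrable in $\beta$. By \eqref{Mdom}, for every fixed $C$,
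\begin{equation}\label{Mstar}
\Big\|\sup_\lambda|M_\lambda f|\Big\|_{\ell^p}\lesssim\|f\|_{\ell^p} \qquad \Big(\frac n{n-k}<p\le2\Big).
\end{equation}

\subsection{The minor arc contribution}
For $k\ge3$, the following bound is proved as in \cite[\S3.1]{ACHK1}. The cases $k=2$, $n\in\{5,6\}$ need a different argument.

\begin{prop}\label{prop:minor}
Let $X=\Z^n$. For every $B>0$ there is a $C>0$ such that
\[ \Big\|\sup_{\lambda\in\Gamma(N)}|E_\lambda f|\Big\|_{\ell^2}\lesssim L^{-B}\|f\|_{\ell^2}. \]
\end{prop}

\begin{proof}
Let $\sigma$ be the supremum of $|s_N|$ on $\mathfrak n\times\T$. By Lemma \ref{lem:quoted}(i), it suffices to prove the bound with $\sigma L^{O(1)}$ in place of $L^{-B}$, where the exponent is independent of $C$. If $k\ge3$, then Minkowski's inequality, Plancherel's theorem and Lemma \ref{lem:quoted}(ii) bound the operator norm by a constant times
\[ N^k\int_{\mathfrak n}\sup_\xi|s_N(\theta,\xi)|^n\,d\theta\lesssim\sigma L^{n_*(k)-1}. \]

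Let $k=2$. Write points of $\Z^n$ as $(\by,\by'')\in\Z^2\times\Z^{n-2}$. Let $U''_\theta$ be the operator with multiplier $\prod_{i\ge3}s_N(\theta,\xi_i)$, and put
\[ F(\bz,\by'',m):=\int_{\mathfrak n}e(-m\theta)U''_\theta f(\bz,\by'')\,d\theta \qquad (m\in\Z). \]
The equation $x_1^2+x_2^2=x_3^2+x_4^2$ has $O(N^2L)$ solutions in $[1,N]^4$. Hence $\int_\T|s_N(\theta,\xi)|^4\,d\theta\lesssim N^{-2}L^5$ uniformly in $\xi$. Since $n-2\ge3$, the inequalities of Bessel and Cauchy and Plancherel's theorem give
\begin{equation}\label{F}
\|F\|_{\ell^2}^2\le\|f\|_{\ell^2}^2\,\sup_{\bm\xi}\int_{\mathfrak n}\prod_{i\ge3}|s_N(\theta,\xi_i)|^2\,d\theta\lesssim\sigma^2N^{-2}L^5\|f\|_{\ell^2}^2.
\end{equation}
Expanding $U_{N,\theta}$ in its first two variables, we see that
\[ |E_\lambda f(\by,\by'')|\lesssim L^2\sum_{\bx\in[1,N]^2}|F(\by-\bx,\by'',\lambda-x_1^2-x_2^2)|. \]
Fix $\by''$, and let $\lambda(\by)\in\Gamma(N)$ maximize the left side. The right side is then $L^2$ times the sum of $|F(\cdot,\by'',\cdot)|$ over the set
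\[ \Pi_{\by}:=\{(\by-\bx,\lambda(\by)-x_1^2-x_2^2):\bx\in[1,N]^2\}\subset\Z^3. \]

We have $\#\Pi_{\by}=N^2$, and $\Pi_{\by}\cap\Pi_{\by+\mathbf h}$ is empty if $|\mathbf h|\ge N$. If $0<|\mathbf h|<N$, a point of the intersection corresponds to an $\bx\in[1,N]^2$ with
\[ 2\bx\cdot\mathbf h+h_1^2+h_2^2=\lambda(\by+\mathbf h)-\lambda(\by). \]
This line contains $O(N\gcd(h_1,h_2)/|\mathbf h|)$ such points. Therefore
\[ \sum_{\mathbf h}\#(\Pi_{\by}\cap\Pi_{\by+\mathbf h})\lesssim N^2+\sum_{d\le N}\ \sum_{0<|\mathbf h'|\le N/d}\frac N{|\mathbf h'|}\lesssim N^2L. \]
By Schur's test for the Gram matrix, the map sending a function on $\Z^3$ to its sums over the sets $\Pi_{\by}$ has squared $\ell^2$ norm $O(N^2L)$. Summing over $\by''$ and using \eqref{F}, we obtain
\[ \Big\|\sup_{\lambda\in\Gamma(N)}|E_\lambda f|\Big\|_{\ell^2}^2\lesssim N^2L^5\|F\|_{\ell^2}^2\lesssim\sigma^2L^{10}\|f\|_{\ell^2}^2. \qedhere \]
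\end{proof}

\section{Comparison with the integral maximal function}\label{sec:comparison}

\begin{proof}[Proof of Theorem \ref{thm:primes}]
Note that $n\ge n_*(k)>k^2$. Since $A_*$ is bounded on $\ell^\infty$, we may assume that $n/(n-\kappa)<p<2$. Choose $p_0$ with $n/(n-\kappa)<p_0<p$, and define $t\in(0,1)$ by $1/p=(1-t)/p_0+t/2$. Choose $B$ with $n(1-t)-Bt\le-2$, and take $C$ from Proposition \ref{prop:minor}. The finitely many $\lambda$ belonging to scales below $N_0$ may be ignored.

The operator $B_*$ is bounded on $\ell^{p_0}$, by Theorem \ref{thm:integers} if $k\ge3$ and by the Magyar--Stein--Wainger theorem if $k=2$. For $\lambda\in\Gamma(N)$, \eqref{R} gives
\[ |E_\lambda f|\le|A_\lambda f|+|M_\lambda f|\lesssim L^nB_*|f|+|M_\lambda f|. \]
By \eqref{Mstar}, the operator $f\mapsto\sup_{\lambda\in\Gamma(N)}|E_\lambda f|$ therefore has norm $O(L^n)$ on $\ell^{p_0}$. It has norm $O(L^{-B})$ on $\ell^2$. After linearizing the supremum and interpolating, we find that its norm on $\ell^p$ is $O(L^{-2})$. This is summable over the powers $N$ of $2$. Another application of \eqref{Mstar} completes the proof.
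\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The hypothesis implies that $n\ge n_*(k)$ and $\kappa=k$. So Theorem \ref{thm:primes} gives boundedness for $p>n/(n-k)$.

For the converse, let $f=\mathbf 1_{\{\mathbf 0\}}$. By \eqref{R}, there are $\gtrsim(N/L)^n$ prime vectors $\bp$ with $\form(\bp)\in\Gamma(N)$. All but $O(N^{n-1/2})$ of them have every coordinate larger than $N^{1/2}$. At each of these,
\[ A_*f(\bp)\ge\frac{\log\bp}{R(\form(\bp))}\gtrsim L^nN^{k-n}. \]
Hence $\|A_*f\|_{\ell^{p,\infty}}\gtrsim L^nN^{k-n}(N/L)^{n/p}$ for all large $N$. The right side equals $L^k$ when $p=n/(n-k)$, and it grows like a power of $N$ for smaller $p$.
\end{proof}

\section{The pointwise ergodic theorem}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
We may assume that $p<\infty$. By Theorem \ref{thm:primes} and Calder\'on's transference principle \cite{Calderon}, $\sup_\lambda|\mathcal A_\lambda f|$ is bounded on $L^p(X)$. It is therefore enough to prove convergence for bounded $f$. As $\mathcal A_\lambda1=1$, we may also assume that $\int f\,d\mu=0$.

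Take $C$ from Proposition \ref{prop:minor} with $B=2$. That proposition also transfers to $X$, so
\[ \sum_N\Big\|\sup_{\lambda\in\Gamma(N)}|E_\lambda f|\Big\|_2<\infty. \]
Thus $E_\lambda f\to0$ almost everywhere.

The spectral projection of $f$ onto a rational point has mean zero and is invariant under $T_1^s,\dots,T_n^s$ for some $s\ge1$. By full ergodicity, it vanishes. Proposition \ref{prop:major} and Fubini's theorem now show that, at almost every point of $X$, we have $U_{N,a/q+\beta N^{-k}}f\to0$ for all $a/q$ and almost all $\beta$. Since $n>\max(4,k)$, the same proposition shows that the right side of \eqref{Mdom} lies in $L^2(X)$, and so is finite almost everywhere. Dominated convergence in \eqref{Mdom} gives $M_\lambda f\to0$ almost everywhere.
\end{proof}

\appendix

\section{A maximal estimate for multipliers near rational points}

The following is a form of Bourgain's multi-frequency lemma \cite{Bourgain} for rational frequencies. The system $(X,\mu,T)$ is as in Section \ref{sec:primes}.

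\begin{lemma}\label{lem:multi}
Let $s\ge0$ and $0<\gamma\le1$. Let $\mathcal R\subset\T^n$ consist of rational points whose coordinates have denominators at most $2^s$, and let $G:\mathcal R\to\mathbb C$. For $N$ in some set of powers of $2$, all at least $4^{s+1}$, let $J_N$ be a Borel function that vanishes outside $\mathcal C=4^{-s}[-\frac12,\frac12)^n$. Suppose that on $\mathcal C$,
\[ J_N(\bm\eta)\lesssim\min\{\gamma,\ \gamma^{-1}(N|\bm\eta|)^{-1/k}\}, \qquad J_N(\bm\eta)-J_N(\mathbf 0)\lesssim N|\bm\eta|. \]
If $m_N(\bm\xi)=\sum_{\bm\rho\in\mathcal R}G(\bm\rho)J_N(\bm\xi-\bm\rho)$, then
\[ \Big\|\sup_N|m_N(T)f|\Big\|_2\lesssim(s+1)\gamma\log(2/\gamma)\max|G|\,\|f\|_2. \]
\end{lemma}

\begin{proof}
The cubes $\bm\rho+\mathcal C$ are disjoint. Let $f_1=m(T)f$, where $m=\sum_{\bm\rho}G(\bm\rho)\mathbf 1_{\bm\rho+\mathcal C}$, so that $\|f_1\|_2\le\max|G|\,\|f\|_2$. Let $\Pi_N$ be the spectral projection onto the points within $1/N$ of $\mathcal R$. Then $m_N(T)f-J_N(\mathbf 0)\Pi_Nf_1$ is obtained from $f_1$ by a multiplier whose value at $\bm\rho+\bm\eta$ is
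\[ \lesssim\min\{\gamma,\ N|\bm\eta|,\ \gamma^{-1}(N|\bm\eta|)^{-1/k}\}. \]
The squares of these quantities sum over $N$ to $O(\gamma^2\log(2/\gamma))$. It therefore suffices to prove that $\|\sup_N|\Pi_Nf_1|\|_2\lesssim(s+1)\|f_1\|_2$.

Let $D=(2^s)!$, and let $N_1$ be the least power of $2$ exceeding $4^{s+1}D$. There are $O((s+1)2^s)$ scales $N\le N_1$, and the projections $\Pi_N$ are nested. The Rademacher--Menshov inequality bounds the contribution of these scales by $O((s+1)\|f_1\|_2)$.

For $N>N_1$, put $f_2=\Pi_{N_1}f_1$ and $M=\lfloor N/D\rfloor$. We compare $\Pi_Nf_1=\Pi_Nf_2$ with the ergodic average
\[ M^{-n}\sum_{\mathbf m\in[1,M]^n}f_2\circ T^{D\mathbf m}. \]
Since $D\bm\rho\in\Z^n$, the two multipliers differ at $\bm\rho+\bm\eta$, for $|\bm\eta|\le1/N_1$, by $O(\min\{N|\bm\eta|,(N|\bm\eta|)^{-1}\})$. The squares of these differences have a bounded sum over $N$. The maximal ergodic theorem for $\Z^n$-actions on $L^2$ completes the proof.
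\end{proof}

\end{document}
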